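\documentclass[reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}

\let\Re=\undefined
\DeclareMathOperator{\Re}{Re}
\DeclareMathOperator{\tr}{tr}
\newcommand{\eps}{\varepsilon}

\begin{document}
\title[Multiplicities on surfaces and graphs]{Eigenvalue multiplicities on surfaces and the Colin de Verdi\`ere number of graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that on every closed surface the largest multiplicity of the second eigenvalue of a Schr\"odinger operator equals the largest Colin de Verdi\`ere number of an embedded graph. The result extends to higher eigenvalues and to finite patterns of multiplicities. We also prove that the largest multiplicity of the $k$-th Laplace eigenvalue is nondecreasing in the genus.
\end{abstract}\vspace{1cm}

Let $S$ be a closed connected surface, orientable or not, and let
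\begin{equation}
H=-\Delta_g+V \label{ham}
\end{equation}
where $g$ is a smooth metric and $V$ is a smooth real potential on $S$. Denote the eigenvalues of $H$ by $\lambda_1<\lambda_2\leq\lambda_3\leq\ldots$. Our subject is the number $m_k(S)$, the largest multiplicity of $\lambda_k$ over all $g$ and $V$. Let $C(S)$ be the largest $n$ for which the complete graph $K_n$ embeds in $S$. Colin de Verdi\`ere \cite{cdv86,cdv87} proposed the following formula.

{\bf Conjecture.} For every closed surface, $m_2(S)=C(S)-1$.

The numbers $m_k(S)$ are finite, and the formula is correct when $\chi(S)\geq 0$; see \cite{cheng,besson,cdv87,nad}. S\'evennec \cite{sev} proved that $m_2(S)\leq 5-\chi(S)$ for $\chi(S)<0$, which confirms it for $\chi(S)\geq -3$. In general it is false. Fortier Bourque, Gruda-Mediavilla, Petri and Pineault \cite{fgpp} found hyperbolic surfaces of genus $10$ and $17$ on which the first nonzero Laplace eigenvalue has multiplicity $16$ and $21$.

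Complete graphs enter this problem through a discrete version of (\ref{ham}). All graphs below are finite, simple and connected. For a graph $G$, let $O_G$ be the set of real symmetric matrices $A$ with $A_{ij}<0$ for adjacent vertices and $A_{ij}=0$ for distinct nonadjacent ones. Let $T_G$ be the linear span of $O_G$. An eigenvalue of $A\in O_G$ has the {\it strong Arnold property} if every quadratic form on its eigenspace is the restriction of some $B\in T_G$. Define $\mu_k(G)$ as the largest multiplicity of $\lambda_k(A)$ over those $A\in O_G$ for which $\lambda_k(A)$ has this property. Then $\mu(G)=\mu_2(G)$ is the Colin de Verdi\`ere number. It does not increase under taking minors, $\mu(K_n)=n-1$, and $\mu(G)\leq 3$ exactly when $G$ is planar \cite{cdv90,hls}.

\begin{theorem}(see \cite{cdv87,cdv90})
If $G$ embeds in $S$, then $\mu(G)\leq m_2(S)$. \label{old}
\end{theorem}

Writing $G\subset S$ when $G$ embeds in $S$, we therefore have
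\begin{equation}
C(S)-1\ \leq\ \max_{G\subset S}\mu(G)\ \leq\ m_2(S). \label{chain}
\end{equation}
The conjecture says that both inequalities are equalities. Since it fails, one is left with the following question: is the second inequality always an equality? In other words, do graphs account for all the multiplicity that a surface can carry? As far as we know, the answer was known only for $\chi(S)\geq -3$, where the two ends of (\ref{chain}) agree.

The obstacle is that $m_k(S)$ is defined with no transversality condition. A multiple eigenvalue survives discretization if it satisfies the transversality hypothesis of Arnold \cite{arnold}, but this hypothesis can fail \cite{cdv88}. For perturbations of the potential it says that the products $\phi_a\phi_b$, $a\leq b$, of basic eigenfunctions are linearly independent. This is false already for $\lambda_2$ on the flat square torus, because $\cos^2+\sin^2=1$. For Laplacians, Greilhuber and Kepplinger \cite{gk} showed that the hypothesis holds outside a set of metrics of infinite codimension. Such a statement does not decide our question, since all operators of extremal multiplicity could lie in the exceptional set.

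We will give a positive answer, and we treat several eigenvalues at once. A {\it pattern} is a finite collection $\mathcal I=(I_1,\ldots,I_r)$ of disjoint finite intervals of positive integers. An operator {\it has the pattern} $\mathcal I$ if, for each $j$, the eigenvalues $\lambda_i$ with $i\in I_j$ have a common value $\nu_j$ and no other $\lambda_i$ equals $\nu_j$. We denote the corresponding eigenspace by $E_j$ and fix a real orthonormal basis $\{\phi_{j,a}\}$ in it. Let $Y$ be the space of tuples $X=(X_1,\ldots,X_r)$, where $X_j$ is a real symmetric matrix of size $|I_j|$ with zero trace, and put $\langle X,X'\rangle=\sum_j\tr X_jX_j'$. We write $[M]_0$ for the traceless part of a matrix $M$. A matrix $A\in O_G$ has the pattern $\mathcal I$ {\it transversally} if it has this pattern and the map
\begin{equation}
B\mapsto \Bigl(\bigl[(B\phi_{j,a},\phi_{j,b})_{a,b}\bigr]_0\Bigr)_{j=1}^r \label{first}
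\end{equation}
sends $T_G$ onto $Y$. Since $T_G$ contains the identity, for $r=1$ this is the strong Arnold property. When the pattern covers the whole spectrum, it is the strong multiplicity property of \cite{bfh}. Our main result reads as follows.

\begin{theorem}
For every closed connected surface $S$ and every pattern $\mathcal I$, the following are equivalent:
\begin{itemize}
\item[(a)] some operator (\ref{ham}) on $S$ has the pattern $\mathcal I$;
\item[(b)] for some graph $G\subset S$, some $A\in O_G$ has the pattern $\mathcal I$ transversally;
\item[(c)] every conformal class on $S$ contains a metric for which some operator (\ref{ham}) has the pattern $\mathcal I$.
\end{itemize}
Consequently,
\begin{equation}
m_k(S)=\max_{G\subset S}\mu_k(G),\qquad k=1,2,\ldots \label{main}
\end{equation}
Moreover, for every metric $g$ on $S$ there is a potential $V$ such that $\lambda_k(-\Delta_g+V)$ has multiplicity $m_k(S)$. \label{thm}
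\end{theorem}

\begin{proof}
The new implication is (a)$\Rightarrow$(b). We first replace $H$ by a nearby operator that has the same pattern and is transversal. For this we add rapidly oscillating potentials. They have no effect in the first order of perturbation theory, and suitably separated ones do not interact in the second order. Their second order effects therefore add up, and we will make them cancel in a nondegenerate way. After that, $H$ can be discretized.

Suppose that a self-adjoint operator with discrete spectrum depends smoothly on a finite dimensional parameter $t$ and has the pattern $\mathcal I$ at $t=0$. For small $t$, the eigenvalues with indices in $I_j$ remain separated from the others. So $\{\phi_{j,a}\}$ extends to a smooth orthonormal basis of their spectral subspace. Let $M_j(t)$ be the matrix of the operator in this basis, and put
\[
\Phi(t)=\bigl([M_1(t)]_0,\ldots,[M_r(t)]_0\bigr)\in Y .
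\]
The pattern persists exactly when $\Phi(t)=0$. At such a point the derivative of $\Phi$ is given by (\ref{first}), with $B$ the derivative of the operator. Indeed, the motion of the basis only adds a commutator with a scalar matrix. Put $n=\dim Y$. We call the family {\it transversal} if $t\in\mathbb R^n$ and $d\Phi(0)$ is invertible.

Let $H$ have the pattern $\mathcal I$, and write $\Phi(W)$ for the map that corresponds to $H+W$. Let $R_j$ be the reduced resolvent, equal to $(H-\nu_j)^{-1}$ on $E_j^\perp$ and to zero on $E_j$. Define
\[
Z=\Bigl\{W\in C^\infty(S,\mathbb R):\ \int W\phi_{j,a}\phi_{j,b}=0\ \text{ for all } j,a,b\Bigr\}.
\]
For $W\in Z$, second order perturbation theory gives
\begin{equation}
\Phi(\eps W)=\eps^2Q(W)+O(\eps^3),\qquad
Q(W)=\Bigl(-\gamma_j\bigl[(R_jW\phi_{j,a},W\phi_{j,b})_{a,b}\bigr]_0\Bigr)_{j=1}^r \label{second}
\end{equation}
with $\gamma_j=1$. For later use we allow arbitrary $\gamma_j>0$. The formula defines $Q$ for all smooth $W$. We denote the associated symmetric bilinear map by $Q(W,W')$.

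\begin{lemma}
Let $X\in Y$ be nonzero and let $f_1,\ldots,f_N$ be smooth functions. Then there is a smooth real $W$, orthogonal to all $f_l$, with $\langle X,Q(W)\rangle>0$. \label{sign}
\end{lemma}

\begin{proof}
Take $W_\tau=\chi\cos(\tau\psi)$, where $\chi,\psi$ are smooth and real, $\nabla\psi\neq0$ on the support of $\chi$, and $\tau\to\infty$. Since $\int W_\tau f_l=O(\tau^{-\infty})$, projecting $W_\tau$ on the orthogonal complement of the $f_l$ changes $Q(W_\tau)$ by $O(\tau^{-\infty})$. So it suffices to choose $\chi$ and $\psi$ such that $\langle X,Q(W_\tau)\rangle$ is asymptotic to a positive multiple of a power of $\tau$.

Put $L=2\nabla\psi\cdot\nabla+\Delta\psi$. For $\phi\in E_j$ and any differential operator $D$,
\begin{equation}
(H-\nu_j)\bigl(e^{i\tau\psi}D\phi\bigr)=e^{i\tau\psi}\bigl(\tau^2|\nabla\psi|^2D-i\tau LD+[H,D]\bigr)\phi . \label{conj}
\end{equation}
Define $D_{-1}=0$, $D_0=\chi|\nabla\psi|^{-2}$ and
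\[
D_s=|\nabla\psi|^{-2}\bigl(iLD_{s-1}-[H,D_{s-2}]\bigr),\qquad s\geq1 .
\]
These operators do not depend on $j$. By induction,
\begin{equation}
D_s=(2i)^s\chi\,|\nabla\psi|^{-2s-2}(\nabla\psi\cdot\nabla)^s+\text{(terms of order less than $s$)}. \label{lead}
\end{equation}
By (\ref{conj}), the function $w=e^{i\tau\psi}\sum_{s\leq q}\tau^{-2-s}D_s\phi$ satisfies
\[
(H-\nu_j)w=\chi e^{i\tau\psi}\phi+O(\tau^{-q-1}).
\]
Its projection on $E_j$ is $O(\tau^{-\infty})$. Hence $R_j(\chi e^{i\tau\psi}\phi)=w+O(\tau^{-q-1})$ in $L^2$, for every $q$. We substitute the real part of this relation in (\ref{second}) and discard the integrals that contain $e^{\pm2i\tau\psi}$, which are $O(\tau^{-\infty})$. This gives the asymptotic expansion
\begin{equation}
\langle X,Q(W_\tau)\rangle\sim-\frac12\Re\sum_{s\geq0}\tau^{-2-s}\int_S\chi(x)\,\bigl(D_sF(x,\cdot)\bigr)(x)\,dA(x), \label{exp}
\end{equation}
where
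\[
F=\sum_j\gamma_jF_j,\qquad F_j(x,y)=\sum_{a,b}(X_j)_{ab}\,\phi_{j,a}(x)\phi_{j,b}(y).
\]

We claim that $F$ does not vanish to infinite order along the whole diagonal. If it did, so would the functions
\begin{equation}
H_y^qF=\sum_j\gamma_j\nu_j^qF_j,\qquad q=0,1,\ldots \label{power}
\end{equation}
The $\nu_j$ are distinct, so each $F_j$ would have this property too. Then $F_j(x,\cdot)$ would be an element of $E_j$ with a zero of infinite order at $x$. By the strong unique continuation theorem \cite{aron}, it would vanish identically for every $x$. This gives $X=0$, a contradiction.

Let $p\geq0$ be the largest integer such that $F(x,y)=O({\rm dist}(x,y)^p)$ on $S\times S$. Let $P_x(h)$, $h\in T_xS$, be the term of degree $p$ in the Taylor series of $F(x,\cdot)$ at $x$. It is smooth in $x$ and is not identically zero. The symmetry of $F$ gives $P_x(h)=P_x(-h)$, so $p$ is even. The terms of (\ref{exp}) with $s<p$ vanish, and (\ref{lead}) yields
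\begin{equation}
\lim_{\tau\to\infty}\tau^{p+2}\langle X,Q(W_\tau)\rangle=-\frac{(2i)^p\,p!}{2}\int_S\chi^2\,\frac{P_x(\nabla\psi)}{|\nabla\psi|^{2p+2}}\,dA . \label{limit}
\end{equation}

It remains to see that $P$ takes both signs. The mean of $P_x$ over the unit circle is a constant multiple of $\Delta_h^{p/2}P_x$. Since $F(x,\cdot)$ vanishes to order $p$ at $x$, (\ref{power}) shows that
\[
(-\Delta_h)^{p/2}P_x=\bigl(H_y^{p/2}F\bigr)(x,x)=\sum_j\gamma_j\nu_j^{p/2}F_j(x,x).
\]
But $\int_SF_j(x,x)\,dA=\tr X_j=0$. Thus $P$ has zero integral over the unit tangent bundle, and so it changes sign. Choose a point $x_0$ and a unit vector $h$ with $-(2i)^pP_{x_0}(h)>0$. Take $\psi$ with $\nabla\psi(x_0)=h$ and a nonzero $\chi$ supported close to $x_0$. Then the limit (\ref{limit}) is positive.
\end{proof}

The next step is an instance of a principle from control theory: a quadratic map that is sufficiently indefinite has a regular zero (see \cite{as}, Chapter 20). We derive it from the colorful Carath\'eodory theorem of B\'ar\'any \cite{bar}. This theorem says that a point which lies in the convex hull of each of $n+1$ subsets of $\mathbb R^n$ is a convex combination of $n+1$ points, one from each subset.

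\begin{lemma}
There are smooth real functions $W_*,w_1,\ldots,w_n$, with $W_*$ arbitrarily small in $C^\infty$, such that $\Phi(W_*)=0$ and the map $t\mapsto\Phi(W_*+\sum t_lw_l)$ has invertible derivative at $t=0$. \label{regular}
\end{lemma}

\begin{proof}
We may assume $n>0$. Let $e_1,\ldots,e_n$ be a basis of $Y$. We construct finite dimensional subspaces $Z_1,Z_2,\ldots$ of $Z$ such that $Q(Z_i,Z_{i'})=0$ for $i\neq i'$ and the convex hull of each $Q(Z_i)$ is $Y$. Suppose that $Z_1,\ldots,Z_{i-1}$ have been chosen, and let
\[
Z'=\{W\in Z:\ Q(W,W')=0\ \text{ for all } W'\in Z_1+\ldots+Z_{i-1}\}.
\]
The operators $R_j$ preserve smoothness, so $Z'$ is defined by orthogonality to finitely many smooth functions. By Lemma \ref{sign}, the convex cone generated by $Q(Z')$ lies in no closed half-space. It is therefore all of $Y$. Finitely many elements of $Z'$ suffice to generate the vectors $\pm e_l$, and we let $Z_i$ be their span.

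Assign to each of the $2n$ vectors $\pm e_l$ its own group of $n+1$ of these subspaces. B\'ar\'any's theorem gives $W_i\in Z_i$ and $\theta_i\geq0$, with $i$ in that group, such that
\[
\pm e_l=\sum_i\theta_iQ(W_i)=Q(W_l^\pm),\qquad W_l^\pm=\sum_i\sqrt{\theta_i}\,W_i .
\]
The $2n$ functions $W_l^\pm$ are pairwise orthogonal with respect to $Q$. So for $s\in\mathbb R^n$,
\[
W(s)=\sum_l\bigl((1+s_l)W_l^++W_l^-\bigr)\quad\text{satisfies}\quad Q(W(s))=\sum_l(2s_l+s_l^2)e_l .
\]
By (\ref{second}), the map $(\eps,s)\mapsto\eps^{-2}\Phi(\eps W(s))$ extends smoothly to $\eps=0$, where it equals $Q(W(s))$. It vanishes at $(0,0)$, and its derivative in $s$ is invertible there. The implicit function theorem gives a curve of zeros $s(\eps)$ along which this derivative stays invertible. Take $W_*=\eps W(s(\eps))$ with a small $\eps\neq0$, and $w_l=W_l^+$.
\end{proof}

We also need to move a transversal pattern from one eigenvalue problem to another. The method is due to Colin de Verdi\`ere \cite{cdv86,cdv88}, and we give the version that we use. By a {\it family} we now mean a pair of bounded quadratic forms $a_t,b_t$ on a real Hilbert space $\mathcal D$, norm continuous in $t$, such that $b_t$ is positive definite and compact and $a_t+Cb_t$ is coercive for some $C$. Its eigenvalues $\lambda_i(t)$ are the min-max values of $a_t/b_t$, and orthogonality refers to $b_t$. We put $\lambda_i=+\infty$ for $i>\dim\mathcal D$.

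Let $(a_t,b_t)$ be smooth in $t$, have the pattern $\mathcal I$ at $t=0$, and be transversal. Choose $K$, at least as large as all indices in $\mathcal I$, with $\lambda_K(0)<\lambda_{K+1}(0)$. Let $t$ range over a closed ball about $0$ on which this gap persists and $\Phi$ is a diffeomorphism. Denote by $\mathcal F_t$ the span of the first $K$ eigenvectors.

\begin{lemma}
Let $(a^\eps_t,b^\eps_t)$ be families on spaces $\mathcal D^\eps$, and let $J_\eps:\mathcal D\to\mathcal D^\eps$ be bounded linear maps. Assume that, as $\eps\to0$ and uniformly in $t$,
\begin{itemize}
\item[(i)] $a_t^\eps(J_\eps u)\to a_t(u)$ and $b^\eps_t(J_\eps u)\to1$, uniformly over unit vectors $u\in\mathcal F_t$;
\item[(ii)] $\liminf\lambda_i^\eps(t)\geq\lambda_i(t)$ for $i\leq K+1$.
\end{itemize}
Then for small $\eps$ there are $t_\eps\to0$ at which $(a_t^\eps,b_t^\eps)$ has the pattern $\mathcal I$. The corresponding eigenspaces have orthonormal bases within $o(1)$ of the vectors $J_\eps u^\eps_{j,a}$, where $u^\eps_{j,a}\in\mathcal F_{t_\eps}$ and $u^\eps_{j,a}\to\phi_{j,a}$. \label{transfer}
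\end{lemma}

\begin{proof}
By (i), (ii) and the min-max principle, $\lambda_i^\eps\to\lambda_i$ for $i\leq K$. Adding a multiple of $b$ to $a$, we may assume that all eigenvalues exceed $1$. Let $u_1(t),\ldots,u_K(t)$ be a smooth orthonormal basis of $\mathcal F_t$, and let $M(t)$ be the matrix of $a_t$ in it. Orthonormalize the vectors $J_\eps u_i(t)$ and call the result $v_i$. Let $\pi_l\in[0,1]$ be the squared norm of the projection of the $l$-th normalized eigenvector of $(a_t^\eps,b_t^\eps)$ on the span of the $v_i$. Then $\sum_l\pi_l=K$, and therefore
\[
\sum_{l>K}\pi_l(\lambda_l^\eps-\lambda_K^\eps)\leq\sum_l\pi_l\lambda_l^\eps-\sum_{l\leq K}\lambda_l^\eps=\sum_{i\leq K}a_t^\eps(v_i)-\sum_{l\leq K}\lambda_l^\eps=o(1).
\]
Because of the gap after $\lambda_K$, it follows that $\sum_{l>K}\pi_l\lambda_l^\eps=o(1)$. Now project the $v_i$ on the span of the first $K$ eigenvectors and orthonormalize again. We obtain a basis of that span, continuous in $t$, in which the matrix $M^\eps(t)$ of $a_t^\eps$ converges to $M(t)$ uniformly.

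The construction of $\Phi$, applied to symmetric $K\times K$ matrices near $M(0)$, gives a smooth map $\Psi$ into $Y$ whose zeros are the matrices with the pattern $\mathcal I$. By transversality, $\Psi\circ M$ is a diffeomorphism near $t=0$, and it vanishes at $0$. The continuous maps $\Psi\circ M^\eps$ converge to it uniformly there. By Brouwer's theorem they have zeros $t_\eps\to0$. The last assertion follows from $M^\eps(t_\eps)\to M(0)$.
\end{proof}

We can now prove that (a) implies (b). Put $V_t=V+W_*+\sum t_lw_l$. By Lemma \ref{regular}, the forms
\[
a_t(u)=\int_S\bigl(|\nabla u|^2+V_tu^2\bigr)dA,\qquad b(u)=\int_Su^2\,dA
\]
on $H^1(S)$ make a transversal family with the pattern $\mathcal I$ at $t=0$.

Take a smooth triangulation of $S$ and subdivide it regularly and finely. On each small triangle, replace $g$ by the flat metric with the same side lengths. We get a polyhedral metric $g_\eps$ with $(1-\eps)g\leq g_\eps\leq(1+\eps)g$. By the theorem of Burago and Zalgaller \cite{bz,saraf}, every closed polyhedral surface has a triangulation by flat acute triangles. Take one for $g_\eps$ and cut each triangle into $4^q$ similar ones. Let $G$ be the graph of the resulting triangulation, with vertices $x_i$. Let $\mathcal D^\eps\subset H^1(S)$ consist of the continuous functions that are affine on each triangle, and let $J_\eps$ be the orthogonal projection of $H^1(S)$ on $\mathcal D^\eps$. These spaces increase with $q$ and their union is dense. We choose $q$ so large that the mesh is less than $\eps$ and $\|J_\eps u-u\|_{H^1}\leq\eps$ for all $t$ and all unit vectors $u\in\mathcal F_t$.

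For $u\in\mathcal D^\eps$ with vertex values $u_i$, the Dirichlet integral in the metric $g_\eps$ is a sum over the edges,
\[
\sum_{ij}c_{ij}(u_i-u_j)^2,\qquad c_{ij}=\tfrac12(\cot\alpha_{ij}+\cot\beta_{ij}),
\]
where $\alpha_{ij},\beta_{ij}$ are the angles opposite to the edge $ij$. They are acute, so $c_{ij}>0$. Let $d_i$ be one third of the total $g_\eps$-area of the triangles at $x_i$, and put
\[
a_t^\eps(u)=\sum_{ij}c_{ij}(u_i-u_j)^2+\sum_id_iV_t(x_i)u_i^2,\qquad b^\eps(u)=\sum_id_iu_i^2 .
\]
On a triangle with vertex $x_i$ we have $|u-u_i|\leq C\eps|\nabla u|$. Hence, for every smooth $w$,
\begin{equation}
\Bigl|\sum_id_iw(x_i)u_i^2-\int_Swu^2\,dA\Bigr|\leq C\eps\|w\|_{C^1}\|u\|_{H^1}^2 . \label{quad}
\end{equation}
So on $\mathcal D^\eps$ the forms $a_t^\eps,b^\eps$ differ from $a_t,b$ by $O(\eps)\|u\|_{H^1}^2$. This gives (i), and it gives (ii) by the min-max principle. Lemma \ref{transfer} now provides $t_\eps$. In the coordinates $\sqrt{d_i}\,u_i$, the form $a^\eps_{t_\eps}$ is given by a matrix $A\in O_G$ with the pattern $\mathcal I$.

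To check transversality, apply (\ref{first}) to the diagonal matrices $B_l={\rm diag}(w_l(x_i))$, which belong to $T_G$. By (\ref{quad}) and the last assertion of Lemma \ref{transfer}, their images converge to the vectors
\[
\Bigl(\Bigl[\Bigl(\int w_l\,\phi_{j,a}\phi_{j,b}\Bigr)_{a,b}\Bigr]_0\Bigr)_{j=1}^r,\qquad l=1,\ldots,n,
\]
where $\phi_{j,a}$ are now the eigenfunctions of $H+W_*$. By Lemma \ref{regular}, these vectors form a basis of $Y$. So for small $\eps$ the matrix $A$ has the pattern transversally, and (b) is proved.

The implication (b)$\Rightarrow$(c) is essentially the construction behind Theorem \ref{old}. We include it because we need general patterns and a prescribed conformal class. Fix a metric $g$. Let $G\subset S$ have $K$ vertices, and choose $B_1,\ldots,B_n\in T_G$ so that the family $A_t=A+\sum t_lB_l$ is transversal. For small $t$,
\[
(A_tu,u)=\sum_{e=ij}c_e(t)(u_i-u_j)^2+\sum_iv_i(t)u_i^2,\qquad c_e(t)>0 .
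\]
Thicken the embedded graph to a closed Lipschitz domain. It consists of disjoint discs $U_i$, one for each vertex, and disjoint bands $U_e$, one for each edge, attached to the discs along their two ends. For $e=ij$, let $h_e$ minimize the Dirichlet integral on $U_e$ among the functions equal to $0$ on the end at $U_i$ and to $1$ on the end at $U_j$. Denote the minimum by $\kappa_e>0$. For $u\in\mathbb R^K$, define $Ju$ as $u_i$ on $U_i$ and as $u_i+(u_j-u_i)h_e$ on $U_e$. Extend it to a function in $H^1(S)$, linearly in $u$.

Fix smooth $\beta_i\geq0$, supported in $U_i$, with $\int\beta_i=1$. Take smooth cutoffs $0\leq\chi_i,\chi_e\leq1$, equal to $1$ on $U_i$ and $U_e$ respectively, and put
\[
\sigma=\eps+\eps^{-1}\sum_i\chi_i+\sum_e\frac{c_e(t)}{\kappa_e}\chi_e,\qquad\rho=\eps^2+\sum_i\beta_i,
\]
\[
a_t^\eps(f)=\int_S\Bigl(\sigma|\nabla f|^2+\sum_iv_i(t)\beta_if^2\Bigr)dA,\qquad b^\eps(f)=\int_S\rho f^2\,dA .
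\]
If the supports of the cutoffs shrink to $U_i$ and $U_e$ fast enough as $\eps\to0$, then (i) holds with $J_\eps=J$.

To verify (ii), let $b^\eps(f)=1$ and $a_t^\eps(f)\leq C$, and put $u_i=\int\beta_if$. Then $\int\sigma|\nabla f|^2$ is bounded, and the Poincar\'e inequality gives
\[
\|f-u_i\|^2_{H^1(U_i)}=O(\eps),\qquad\eps^2\int_Sf^2=O(\eps).
\]
In particular, $|u|^2=1+o(1)$. We can change $f$ by $O(\sqrt\eps)$ in $H^1(S)$ so that it equals $u_i$ on each $U_i$. Hence $\int_{U_e}|\nabla f|^2\geq\kappa_e(u_i-u_j)^2-o(1)$, and so $a_t^\eps(f)\geq(A_tu,u)-o(1)$. The map $f\mapsto u$ is linear, so the min-max principle gives (ii) for $i\leq K$. This map has a nontrivial kernel on every space of dimension $K+1$, which shows that $\lambda_{K+1}^\eps\to\infty$.

By Lemma \ref{transfer}, the pair $(a_t^\eps,b^\eps)$ has the pattern $\mathcal I$ for some $\eps$ and $t$. The substitution $f=\sigma^{-1/2}\tilde f$ turns it into
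\[
\int_S\Bigl(|\nabla\tilde f|^2+\Bigl(\frac{\Delta\sqrt\sigma}{\sqrt\sigma}+\sum_i\frac{v_i\beta_i}{\sigma}\Bigr)\tilde f^2\Bigr)dA,\qquad\int_S\frac\rho\sigma\,\tilde f^2\,dA .
\]
The Dirichlet integral is conformally invariant, so these are the forms of an operator (\ref{ham}) for the metric $(\rho/\sigma)g$. This proves (c), and (c) trivially implies (a).

Formula (\ref{main}) is the equivalence of (a) and (b) for patterns that consist of one interval $I$ containing $k$. Finally, let such an $I$ have length $m_k(S)$ and satisfy (a), and let $g$ be any metric. By (c), some operator $-\Delta_{\omega g}+V$ has an eigenvalue $\nu$ whose set of indices is $I$. The form $\int(|\nabla f|^2+\omega(V-\nu)f^2)\,dA_g$ then has index $\min I-1$ and nullity $|I|$. So $\lambda_k(-\Delta_g+\omega(V-\nu))=0$, with multiplicity $m_k(S)$.
\end{proof}

The maximum in (\ref{main}) for $k=2$ is attained by all sufficiently dense embeddings. Recall that the face-width of an embedded graph is the least number of points in which a noncontractible closed curve meets it. Robertson and Seymour \cite{rs} proved that, if $S$ is not the sphere, any given graph $G_0\subset S$ is a minor of every graph embedded in $S$ with large enough face-width. Take $G_0$ extremal in (\ref{main}). Since $\mu$ is monotone under minors, we get
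\[
\mu(G)=m_2(S)
\]
for every graph embedded in $S$ whose face-width exceeds a constant depending only on $S$.

A graph that embeds in $S$ also embeds in any connected sum $S\#S'$. So (\ref{main}) shows that $m_k(S\#S')\geq m_k(S)$. This does not follow from the convergence of eigenvalues under the addition of a small handle, because the handle may split a multiple eigenvalue. For Laplacians we have no formula like (\ref{main}), since the potential produced in (b)$\Rightarrow$(c) is not constant. The monotonicity is nevertheless true for them.

\begin{theorem}
Let $S$ and $S'$ be closed connected surfaces. Every pattern of a Laplace--Beltrami operator on $S$ is also a pattern of a Laplace--Beltrami operator on $S\#S'$. In particular, the largest multiplicity of the $k$-th Laplace eigenvalue is nondecreasing in the genus, both for orientable and for nonorientable surfaces. \label{lap}
\end{theorem}

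\begin{proof}
Let $-\Delta_g$ have the pattern $\mathcal I$. For the metric $(1+W)g$ the eigenvalue problem is $-\Delta_gu=\lambda(1+W)u$. Let $\Phi(W)$ now refer to this problem. For $W\in Z$, the spectral subspace near $\nu_j$ for the metric $(1+\eps W)g$ is spanned by functions
\[
\phi_{j,a}+\eps\nu_jR_jW\phi_{j,a}+O(\eps^2).
\]
Evaluating the form $\int(|\nabla u|^2-\nu_j(1+\eps W)u^2)\,dA$ on them, we obtain (\ref{second}) with $\gamma_j=\nu_j^2$. The eigenvalue $0$ is simple and contributes nothing to $Y$, so Lemmas \ref{sign} and \ref{regular} apply. They give a transversal family
\[
a(u)=\int_S|\nabla u|^2dA_0,\qquad b_t(u)=\int_S\omega_tu^2dA_0
\]
with the pattern $\mathcal I$ at $t=0$. Here the functions $\omega_t$ are smooth and positive. The reference metric $g_0$ is conformal to $g$, and we choose it to be Euclidean in a coordinate disc centered at $z=0$.

Remove a point from $S'$ and give the rest a metric that is isometric to the exterior of the unit disc outside a compact part $\Sigma$. Replace the disc $|z|<\eps$ in $(S,g_0)$ by $\Sigma$ scaled by the factor $\eps$. This gives a smooth metric on $S\#S'$. Let $\omega_t^\eps$ equal $\omega_t$ outside $|z|<2\eps$ and equal $1$ near $\eps\Sigma$, with interpolation by a cutoff in between. Let $a^\eps,b_t^\eps$ be the corresponding forms on $H^1(S\#S')$.

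Put $J_\eps u=\zeta_\eps u$, where $\zeta_\eps$ is the logarithmic cutoff that passes from $0$ at $|z|=2\eps$ to $1$ at $|z|=\sqrt\eps$. Then $\|\nabla\zeta_\eps\|_2\to0$. The unit vectors of $\mathcal F_t$ are uniformly bounded in $C^1$, so (i) holds.

For (ii), let $t_\eps\to t$ and let $f_\eps$ be functions with $a^\eps(f_\eps)+b_{t_\eps}^\eps(f_\eps)\leq C$. Restrict $f_\eps$ to the complement of $\eps\Sigma$ and extend it harmonically into the disc $|z|<\eps$. By scaling, the extensions are bounded in $H^1(S)$. Along a subsequence they converge to some $u$, weakly in $H^1$ and strongly in $L^2$. The scaled Poincar\'e inequality gives
\[
\int_{\eps\Sigma}f_\eps^2\leq C\eps^2a^\eps(f_\eps)+C\int_{\eps<|z|<2\eps}f_\eps^2\to0,
\]
so $b^\eps_{t_\eps}(f_\eps)\to b_t(u)$. Lower semicontinuity on the complement of each fixed small disc gives $\liminf a^\eps(f_\eps)\geq a(u)$. We apply this to the linear combinations of the first $i$ eigenfunctions, whose eigenvalues we may assume bounded, and obtain (ii) from the min-max principle. Lemma \ref{transfer} now gives a metric on $S\#S'$ whose Laplacian has the pattern $\mathcal I$.
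\end{proof}

{\bf Remark.} By Theorem \ref{lap} and the examples of \cite{fgpp}, the first nonzero Laplace eigenvalue can have multiplicity $16$ on every orientable surface of genus at least $10$, and multiplicity $21$ from genus $17$ on. This exceeds $C(S)-1$ in each genus from $10$ to $15$ and from $17$ to $28$. Our results do not give the value of $m_2(S)$, and we do not know whether it is always attained by a Laplacian.

\end{document}
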